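\documentclass[letterpaper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1in,bottom=1in,left=1in,right=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\M}{\mathcal{M}}

\title{A note on the Renormalized Volume of Poincar\'e--Einstein fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A conformal manifold can have infinitely many Poincar\'e--Einstein fillings, and the AdS/CFT correspondence selects the one of least renormalized volume. Maldacena conjectured that every closed Riemann surface of genus $g\geq2$ has a Schottky filling of negative renormalized volume. The Fuchsian wormhole joining the surface to its mirror image would then never be selected. We disprove this conjecture. There is a constant $c>0$ such that, with probability tending to one as $g\to\infty$, every Poincar\'e--Einstein filling of a random surface of genus $g$, whatever its topology, has renormalized volume greater than $cg$. This holds for the Weil--Petersson measure and for random covers of any fixed surface.
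\end{abstract}

\maketitle

\section{Introduction}

Let $\overline X$ be a compact oriented manifold of dimension $n+1$, with interior $X$ and boundary $\Sigma$. A metric $g_+$ on $X$ is \textit{conformally compact Poincar\'e--Einstein} if
$$
\mathrm{Ric}_{g_+}=-ng_+
$$
and $x^2g_+$ extends to a metric on $\overline X$ for a boundary defining function $x$. The conformal class induced on $\Sigma$ is the \textit{conformal infinity}, and we call $(X,g_+)$ a \textit{filling} of it.

The basic questions about fillings concern their existence, uniqueness and compactness. Most of what is known requires the conformal infinity to have positive or nonnegative Yamabe type. The compactness problem in this setting was studied by Chang, Ge and Qing \cite{CGQ,CG}, and Wang and Zhou \cite{WZ} compared the compactifications in which it can be posed. For recent progress on the four-ball see \cite{Lo,MWYZ}. Without positivity the picture changes. The fillings of a fixed conformal class need not form a compact family \cite{An}. Moreover, a connected filling can have two boundary components, which the theorem of Witten and Yau \cite{WY} forbids in the positive case. Such a filling is called a \textit{wormhole}.

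When there are many fillings, one has to choose among them. The AdS/CFT correspondence \cite{Wi} selects the filling of least action, that is, of least renormalized volume \cite{Gr}. Maldacena and Maoz \cite{MM} pointed out that wormholes are in tension with this correspondence, because the partition function of a disjoint union should be a product. It is therefore important to know whether a wormhole can be preferred to all disconnected fillings.

The question has a precise form for $n=2$, where the fillings are the convex cocompact hyperbolic $3$-manifolds. Let $\Sigma$ be a closed Riemann surface whose components have genus at least two. Let $h$ be its hyperbolic metric and $x$ the geodesic defining function associated with $h$. The \textit{renormalized volume} $V_R(X)$ is defined by
$$
\Vol\{x>2e^{-t}\}=\frac{\Area(\Sigma,h)}{8}\,e^{2t}+\frac{\Area(\Sigma,h)}{2}\,t+V_R(X)+o(1),\qquad t\to\infty.
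$$
If $\Sigma$ is connected and $\overline\Sigma$ is its mirror image, then $\Sigma\sqcup\overline\Sigma$ is filled by the \textit{Fuchsian wormhole}
$$
\left(\mathbb{R}\times\Sigma,\ dt^2+\cosh^2t\;h\right),\qquad\text{for which } V_R=0 .
$$
The surface $\Sigma$ alone has infinitely many fillings. Those diffeomorphic to the interior of a handlebody are called \textit{Schottky}. The following statement would imply that the Fuchsian wormhole is never preferred.

\begin{conjecture}[Maldacena; see \cite{VP,CGS}]
Every closed connected Riemann surface of genus $g\geq2$ has a Schottky filling with $V_R<0$.
\end{conjecture}

Vargas Pallete \cite{VP} bounded the renormalized volume of Schottky fillings from above in terms of extremal lengths, and obtained partial positive answers. Cremaschi, Giovannini and Schlenker \cite{CGS} proved the conjecture for surfaces with enough short geodesics. In the other direction, Bridgeman, Brock and Bromberg \cite{BBB} proved that $V_R\geq0$ when the boundary is incompressible. For compressible boundary, the lower bounds of \cite{BC,BBB} allow negative values of order $g$.

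\vspace{0.1in}
Our main result shows that the conjecture fails for almost every surface of large genus, and that no other choice of topology restores it.

\begin{theorem}\label{thm.main}
There is a universal constant $c>0$ with the following properties.
\begin{itemize}
\item[(a)] Choose $\Sigma$ in the moduli space $\M_g$ according to the Weil--Petersson probability measure. With probability tending to $1$ as $g\to\infty$, every Poincar\'e--Einstein filling $X$ of $\Sigma$ satisfies
\begin{equation}\label{eq.main}
V_R(X)>cg .
\end{equation}
\item[(b)] Let $S$ be a closed oriented hyperbolic surface. Let $\Sigma\to S$ be the cover of degree $N$ defined by a uniformly random homomorphism $\pi_1S\to\mathfrak S_N$. With probability tending to $1$ as $N\to\infty$, the surface $\Sigma$ is connected and every Poincar\'e--Einstein filling of $\Sigma$ satisfies \eqref{eq.main}, where $g$ is the genus of $\Sigma$.
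\end{itemize}
\end{theorem}

The proof has three steps. Suppose that $\Sigma$ has few short geodesics and has a filling with $V_R\leq cg$. First, we move $\Sigma$ a bounded Teichm\"uller distance to an almost critical point of $V_R$, where the convex core has small volume and little bending. This step is modelled on the gradient flow of \cite{BBB}, which we replace by a minimization in the manner of Ekeland \cite{Ek}. Second, we show that the cut locus of the conformal infinity then defines a free involution on most of the surface. Third, we use the involution to encode the surface by a graph with at most about $\frac32g$ independent cycles, instead of the usual $2g$. Up to exponential factors there are $g^{3g/2}$ such graphs, whereas there are $g^{2g}$ surfaces. Counting surfaces at this level of precision follows Kahn and Markovic \cite{KM} and Fletcher, Kahn and Markovic \cite{FKM}.

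\vspace{0.1in}
Taking $S$ arithmetic in (b) gives the last assertion below; the rest follows from (a).

\begin{corollary}\label{cor.main}
For every sufficiently large $g$ there is a Riemann surface $\Sigma$ of genus $g$ such that every disconnected filling of $\Sigma\sqcup\overline\Sigma$ has renormalized volume exceeding that of the Fuchsian wormhole by more than $2cg$. In particular, Maldacena's conjecture is false. It is also false for infinitely many arithmetic surfaces.
\end{corollary}

The theorem concerns $n=2$. We make no claim for $n\geq3$, the range considered in \cite{WZ}, or for small genus. The constant $c$ comes in part from a compactness argument and is not computed.

The paper is organized as follows. Section \ref{sec.2} recalls the facts we need about fillings of surfaces. In Section \ref{sec.3} we deform a filling of small renormalized volume to one with small convex core. Section \ref{sec.4} constructs the involution and Section \ref{sec.5} the graph. Theorem \ref{thm.main} is proved in Section \ref{sec.6}. The appendix bounds the Weil--Petersson volume of a small Teichm\"uller ball.

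\section{Poincar\'e--Einstein Manifolds with Two-Dimensional Infinity}\label{sec.2}

From now on $\Sigma$ is connected, of genus $g\geq2$. Distances, areas and the injectivity radius $\inj$ on $\Sigma$ refer to the hyperbolic metric $h$. We write $\D$ for the unit disc.

\subsection{The Convex Core}
A filling of $\Sigma$ has the form $X=\Hy^3/\Gamma$, where $\Gamma\subset\mathrm{PSL}_2(\mathbb C)$ is discrete, torsion free and non-elementary. Let $\Lambda\subset\widehat{\mathbb C}$ be the limit set and $\Omega$ its complement, so that $\Sigma=\Omega/\Gamma$. Write $\rho^2|dz|^2$ for the hyperbolic metric of $\Omega$. Let $\mathrm{CH}\subset\Hy^3$ be the convex hull of $\Lambda$, and let $V_C$ be the volume of the convex core $\mathrm{CH}/\Gamma$.

The \textit{Thurston metric} has density
$$
\hat\rho(y)=\inf\{\rho_D(y):\ y\in D\subset\Omega,\ D\text{ a round disc}\}\geq\rho(y),
$$
where $\rho_D$ is the hyperbolic density of $D$. Its area exceeds the hyperbolic area by the length $L$ of the bending lamination of the convex core (see \cite{BBB}):
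\begin{equation}\label{eq.L}
L=\int_\Sigma\left(\hat\rho^2/\rho^2-1\right)dA .
\end{equation}
The following comparison is \cite[Theorem 3.7]{BBB}; see also \cite{BC}. It does not require the boundary to be incompressible.

\begin{lemma}[Bridgeman--Brock--Bromberg]\label{lem.BBB}
Every convex cocompact hyperbolic $3$-manifold satisfies
$$
V_C-\tfrac12L\leq V_R\leq V_C-\tfrac14L .
$$
\end{lemma}

\subsection{Deformations}
Let $f:\D\to\Omega$ be a universal covering of a component of $\Omega$. Its Schwarzian derivative $Sf$ descends to a holomorphic quadratic differential $\varphi$ on $\Sigma$. Put $\|\varphi\|_1=\int_\Sigma|\varphi|$.

Let $\mathcal T$ be the Teichm\"uller space of $\Sigma$, with the Teichm\"uller distance $d_{\mathcal T}$. By Ahlfors--Bers theory, quasiconformal deformation of $X$ assigns a filling $X_{\Sigma'}$ to every $\Sigma'\in\mathcal T$. The next formula is due to Takhtajan and Zograf, Takhtajan and Teo, and Krasnov and Schlenker; see \cite{TT,KS,BBB}.

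\begin{lemma}\label{lem.var}
The function $F(\Sigma')=V_R(X_{\Sigma'})$ is smooth on $\mathcal T$. Its derivative in the direction of a Beltrami differential $\mu$ is a fixed nonzero multiple of $\mathrm{Re}\int_{\Sigma'}\varphi\mu$. Hence, in the norm dual to the Teichm\"uller metric,
$$
\|dF\|=\kappa\|\varphi\|_1
$$
for a universal constant $\kappa>0$. The same holds when one component of a disconnected conformal infinity is varied.
\end{lemma}

If $d_{\mathcal T}(\Sigma,\Sigma')\leq T$, there is a $K$-quasiconformal homeomorphism $\psi:\Sigma\to\Sigma'$ with $K=e^{2T}$. It changes the lengths of closed geodesics by a factor of at most $K$. Its lift to $\Hy^2$ is a quasi-isometry with constants depending only on $K$. Thus
\begin{equation}\label{eq.qi}
d(\psi y,\psi y')\leq C(T)\left(d(y,y')+1\right),
\end{equation}
and the same holds for $\psi^{-1}$. See \cite{Hu} for these facts.

\subsection{Short Geodesics}
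For $0<\delta\leq1$, let $\M_g(\delta,m,R)$ be the set of surfaces of genus $g$ with systole at least $\delta$ and with at most $m$ primitive closed geodesics of length at most $R$. By the previous paragraph,
\begin{equation}\label{eq.short}
\Sigma\in\M_g(\delta,m,2K),\quad d_{\mathcal T}(\Sigma,\Sigma')\leq T\quad\Longrightarrow\quad\Sigma'\in\M_g(\delta/K,m,2).
\end{equation}

\begin{lemma}\label{lem.thin}
If $\Sigma\in\M_g(\delta,m,2)$, then $\Area\{\inj<1\}\leq5m$.
\end{lemma}
\begin{proof}
A point with $\inj<1$ is the base point of an essential loop of length less than $2$. This loop is homotopic to a power of a primitive geodesic of length $\ell<2$. By the displacement formula in $\Hy^2$, the distance $r$ from the point to that geodesic satisfies $\sinh(\ell/2)\cosh r<\sinh1$. Such a neighborhood of the geodesic has area at most $2\ell\sinh1/\sinh(\ell/2)\leq4\sinh1<5$.
\end{proof}

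\section{Estimates for the Convex Core}\label{sec.3}

\subsection{Normalized Domains}
Given $y\in\Omega$, choose the covering $f$ with $f(0)=y$. Let $A_y$ be the M\"obius transformation with
$$
A_y\circ f(z)=z+O(z^3),
$$
and put $\Omega_y=A_y(\Omega)$. Up to a rotation, $\Omega_y$ depends only on the image of $y$ in $\Sigma$. Its hyperbolic density at $0$ equals $2$.

For $w\in\Hy^3$, let $\nu_w$ be the density of the visual metric on $\widehat{\mathbb C}$ seen from $w$. This is a round metric of area $4\pi$. Let $o=(0,0,1)$ in the upper half-space, and put $o_y=A_y^{-1}(o)$. Then
\begin{equation}\label{eq.visual}
\rho(y)=\nu_{o_y}(y),\qquad\nu_w\leq e^{d(w,w')}\nu_{w'} .
\end{equation}

\begin{definition}
A point $y$ is \textit{$\epsilon$-round} if $\Omega_y\supset(1-\epsilon)\D$. The \textit{local core volume} at $y$ is
$$
v(y)=\Vol\left(\mathrm{CH}\cap B(o_y,1)\right).
$$
Both notions descend to $\Sigma$.
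\end{definition}

\begin{lemma}\label{lem.round}
For each $\epsilon\in(0,1)$ there is a constant $C_\epsilon$, depending only on $\epsilon$, such that the points of $\Sigma$ which are not $\epsilon$-round have area at most $C_\epsilon\|\varphi\|_1$.
\end{lemma}
\begin{proof}
There are $t<1$ and $\theta>0$, depending on $\epsilon$, such that $y$ is $\epsilon$-round whenever
$$
s(y):=\int_{t\D}|Sf|\leq\theta .
$$
Indeed, suppose $f_k=z+O(z^3)$ are locally injective meromorphic functions on $\D$ with $\int_{t_k\D}|Sf_k|\to0$ and $t_k\to1$. Then $Sf_k\to0$ locally uniformly. Since $f_k$ is a quotient of two normalized solutions of $u''+\frac12(Sf_k)u=0$, we get $f_k\to z$ locally uniformly. By Rouch\'e's theorem, $f_k(\D)\supset(1-\epsilon)\D$ for large $k$.

Now $s(y)$ is the integral of $|\varphi|$ over a ball of fixed radius about $y$ in the universal cover of $\Sigma$. By Fubini's theorem, $\int_\Sigma s\,dA$ equals $\|\varphi\|_1$ times the hyperbolic area of $t\D$. The lemma follows from Markov's inequality.
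\end{proof}

\begin{lemma}\label{lem.vol}
We have $\int_\Sigma v\,dA\leq93\,V_C$.
\end{lemma}
\begin{proof}
Integrate the $\Gamma$-invariant set $\{(y,w)\in\Omega\times\mathrm{CH}:d(o_y,w)<1\}$, modulo $\Gamma$, in both orders. This gives
$$
\int_\Sigma v\,dA=\int_{\mathrm{CH}/\Gamma}\Area\{y\in\Omega:d(o_y,w)<1\}\,dw .
$$
On the set in the last integrand, $\rho\leq e\,\nu_w$ by \eqref{eq.visual}. Its area is therefore at most $4\pi e^2<93$.
\end{proof}

\subsection{Bending}

\begin{lemma}\label{lem.bend}
Let $\Sigma\in\M_g(\delta,m,2)$ and $0<\epsilon\leq\frac1{10}$. Every filling of $\Sigma$ satisfies
\begin{itemize}
\item[(1)] $L\leq950g+C(\delta,m)$;
\item[(2)] $L\leq40\epsilon g+75C_\epsilon\|\varphi\|_1+C(\delta,m)$.
\end{itemize}
\end{lemma}
\begin{proof}
Place a point of $\Lambda$ at $\infty$. The covering $f$ with $f(0)=y$ is univalent on $t\D$, where $t=\tanh(\inj(y)/2)$. By Koebe's theorem, $\Omega$ contains the disc of radius $t|f'(0)|/4$ about $y$. Since $\rho(y)=2/|f'(0)|$, we obtain
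$$
\hat\rho(y)\leq4\coth\left(\inj(y)/2\right)\rho(y).
$$
So $\hat\rho^2/\rho^2\leq75$ where $\inj\geq1$. By Lemma \ref{lem.thin}, the set $\{\inj<1\}$ contributes at most $C(\delta,m)$ to \eqref{eq.L}. As $\Area(\Sigma)<4\pi g$, this proves (1).

At an $\epsilon$-round point, $\hat\rho^2/\rho^2-1\leq(1-\epsilon)^{-2}-1\leq3\epsilon$. Together with Lemma \ref{lem.round}, this proves (2).
\end{proof}

\subsection{Almost Critical Points}

\begin{proposition}\label{prop.descent}
For each $\epsilon\in(0,\frac1{10}]$ there is $T=T(\epsilon)$ such that the following holds for all $\delta,m$ and all $g\geq g_0(\epsilon,\delta,m)$. Suppose that $\Sigma\in\M_g(\delta,m,2e^{2T})$ has a filling with $V_R\leq\epsilon g$. Then some $\Sigma'$ with $d_{\mathcal T}(\Sigma,\Sigma')\leq T$ has a filling such that
\begin{itemize}
\item[(1)] the points which are not $\epsilon$-round have area at most $\epsilon g$;
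\item[(2)] $V_C\leq61\epsilon g$.
\end{itemize}
\end{proposition}
\begin{proof}
Put $\eta=\kappa\epsilon/C_\epsilon$ and $T=501/\eta$. Let $F$ be the function of Lemma \ref{lem.var} for the given filling. By \eqref{eq.short}, Lemma \ref{lem.bend} applies at every point of the closed ball of radius $T$ about $\Sigma$. For large $g$, Lemma \ref{lem.BBB} therefore gives
$$
F\geq-\tfrac12L\geq-500g
$$
on this ball. The ball is compact, so the function
$$
F+\eta g\,d_{\mathcal T}(\Sigma,\cdot)
$$
attains its minimum on it at some point $\Sigma'$. Comparison with the center gives
$$
F(\Sigma')\leq\epsilon g,\qquad d_{\mathcal T}(\Sigma,\Sigma')\leq(500+\epsilon)/\eta<T .
$$
Thus $\Sigma'$ is an interior minimum, and $\|dF\|\leq\eta g$ there by the triangle inequality. By Lemma \ref{lem.var}, the filling $X_{\Sigma'}$ satisfies $C_\epsilon\|\varphi\|_1\leq\epsilon g$. Now (1) follows from Lemma \ref{lem.round}. Lemma \ref{lem.bend} gives $L\leq120\epsilon g$ for large $g$. Hence $V_C\leq F(\Sigma')+\frac12L\leq61\epsilon g$.
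\end{proof}

\section{The Cut Locus and Its Involution}\label{sec.4}

\subsection{Definition of the Involution}
Fix a filling of $\Sigma$. For $w\in\Hy^3$, define
$$
u_w=\log(\rho/\nu_w):\Omega\longrightarrow\mathbb R .
$$
One may think of $u_w(y)$ as the renormalized distance from $w$ to $y$. Let $\widetilde U_0$ be the set of $y\in\Omega$ such that, for some $w$, the function $u_w$ has exactly two global minimum points, one of which is $y$. Denote the other one by $\iota(y)$.

\begin{lemma}\label{lem.inv}
The map $\iota$ is a well-defined involution of $\widetilde U_0$. It commutes with $\Gamma$ and induces a fixed point free involution of $\widetilde U_0/\Gamma$.
\end{lemma}
\begin{proof}
Suppose that $y$ minimizes both $u_w$ and $u_{w'}$, with $w\neq w'$. Then $y$ is a critical point of $\nu_w/\nu_{w'}$, so it is an endpoint of the geodesic through $w$ and $w'$. Say $w'$ lies between $w$ and $y$. Then $u_{w'}-u_w=\log(\nu_w/\nu_{w'})$ attains its minimum only at $y$. Hence $y$ is the only minimum point of $u_{w'}$.

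It follows that $y\in\widetilde U_0$ determines its point $w$. So $\iota$ is well defined, $\iota^2=\mathrm{id}$, and $\iota$ commutes with $\Gamma$. Suppose that $\iota(y)=\gamma y$ with $\gamma\in\Gamma$. The point determined by $\iota(y)$ is $w$, and the point determined by $\gamma y$ is $\gamma w$. Since $\Gamma$ acts freely on $\Hy^3$, we get $\gamma=1$. This contradicts $\iota(y)\neq y$.
\end{proof}

Let $\widetilde U$ be the set of points with an open neighborhood in $\Omega$ which lies in $\widetilde U_0$, and which $\iota$ maps diffeomorphically onto an open set with
\begin{equation}\label{eq.bilip}
\tfrac14h\leq\iota^*h\leq4h .
\end{equation}
This set is open and invariant under $\iota$ and $\Gamma$. So $U=\widetilde U/\Gamma$ is an open subset of $\Sigma$, carrying a smooth free involution $\iota$ that satisfies \eqref{eq.bilip}.

\subsection{Points with Small Local Core Volume}

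\begin{lemma}\label{lem.window}
There is a universal constant $\epsilon_1\in(0,1)$ with the following property. If $y\in\Sigma$ is $\epsilon_1$-round and $v(y)\leq\epsilon_1$, then $B(y,5)\subset U$.
\end{lemma}
\begin{proof}
Consider a sequence of fillings with points $y_k$ that are $\frac1k$-round and satisfy $v(y_k)\leq\frac1k$. It suffices to prove the conclusion for large $k$ along a subsequence. Write $\Omega_k$ for the normalized domain, $\Lambda_k$ for its complement and $\rho_k$ for its hyperbolic density. We may assume that $\Lambda_k\to\Lambda_\infty$ in the Hausdorff topology.

\textit{Step 1: $\Lambda_\infty=\partial\D$.}
Roundness gives $\Lambda_\infty\cap\D=\emptyset$. Suppose that $\Lambda_\infty$ misses a point of $\partial\D$. Then it misses the union $D'$ of $\D$ with a small disc about that point. Compact subsets of $D'$ lie in $\Omega_k$ for large $k$, so
$$
2=\limsup\rho_k(0)\leq\rho_{D'}(0)<2,
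$$
which is absurd. Hence $\Lambda_\infty\supset\partial\D$.

If $\Lambda_\infty$ had a further point, its convex hull would have nonempty interior and would contain $o$. Some fixed small ball inside $B(o,1)$ would then lie in the convex hull of $\Lambda_k$ for all large $k$. This contradicts $v(y_k)\to0$.

\textit{Step 2: convergence of the metrics.}
Let $D_+=\D$, let $D_-$ be the opposite disc, and let $\rho_\infty$ be the hyperbolic density of $D_+\cup D_-$. In this step densities are measured against the spherical metric. We claim that if $z_k\in\Omega_k$ and $z_k\to z$, then
\begin{equation}\label{eq.conv}
\rho_k(z_k)\to\rho_\infty(z)\quad\text{if }z\notin\partial\D,\qquad
\rho_k(z_k)\to\infty\quad\text{if }z\in\partial\D .
\end{equation}
For $z\notin\partial\D$, the bound $\limsup\rho_k(z_k)\leq\rho_\infty(z)$ holds because compact subsets of $D_\pm$ eventually lie in $\Omega_k$.

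For the lower bounds, take covering maps $f_k:\D\to\Omega_k$ with $f_k(0)=z_k$. They omit three uniformly separated points, so they form a normal family. Along any subsequence on which $\rho_k(z_k)$ is bounded, a limit of the $f_k$ is nonconstant. By Hurwitz's theorem it omits $\partial\D$. Hence $z\notin\partial\D$, and the Schwarz lemma gives $\liminf\rho_k(z_k)\geq\rho_\infty(z)$. This proves \eqref{eq.conv}. By elliptic regularity for the curvature equation, $\rho_k\to\rho_\infty$ smoothly on compact subsets of $D_+\cup D_-$.

\textit{Step 3: the involution.}
Let $P\subset\Hy^3$ be the plane bounded by $\partial\D$. Let $t(w)$ be the signed distance from $P$, positive on the side of $D_+$. For $w=(0,0,s)$ and $z\in D_+$ we have
$$
\log\frac{\rho_\infty}{\nu_w}(z)=\log\frac{s^2+|z|^2}{s(1-|z|^2)} .
$$
By symmetry, for every $w$ the function $\log(\rho_\infty/\nu_w)$ has exactly one critical point $y_\pm(w)$ in $D_\pm$. It is a nondegenerate minimum, with value $\mp t(w)$. The maps $y_\pm:P\to D_\pm$ are isometries.

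Let $w$ range over $B(o,10)$, and let $u^k_w$ be the function $u_w$ for $\Omega_k$. By Step 2 and the implicit function theorem, for large $k$ the function $u^k_w$ has nondegenerate local minima $y^k_\pm(w)$, and $y^k_\pm\to y_\pm$ smoothly in $w$. By \eqref{eq.conv}, its global minimum is attained at one or both of these points and nowhere else. The difference
$$
u^k_w\big(y^k_+(w)\big)-u^k_w\big(y^k_-(w)\big)
$$
converges smoothly to $-2t(w)$. So its zero set $P_k$ converges smoothly to $P$, and for $w\in P_k$ there are exactly two global minimum points.

The maps $y^k_\pm$ restrict to almost isometric embeddings of $P_k\cap B(o,9)$. For large $k$ the image of $y_+^k$ contains the ball of radius $5$ about $0$ in $\Omega_k$. On that image $\iota=y^k_-\circ(y^k_+)^{-1}$, which satisfies \eqref{eq.bilip}. Hence $B(y_k,5)\subset U$.
\end{proof}

\section{Graphs Associated with an Involution}\label{sec.5}

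The following proposition is where the involution saves a definite proportion of the cycles. Its proof uses the greedy spanner of \cite{ADDJS}.

\begin{proposition}\label{prop.graph}
There are universal constants $\epsilon_0\in(0,1)$ and $A$ with the following property. Let $\Sigma$ be a closed oriented hyperbolic surface of genus $g$. Let $U\subset\Sigma$ be an open set with a smooth free involution $\iota$ satisfying \eqref{eq.bilip}. Let $Z\subset\Sigma$ be a maximal $1$-separated set. Assume that $|Z|\leq17g$, and that $B(z,4)\subset U$ for all but at most $\epsilon_0g$ points $z\in Z$. Then there is a connected graph $H$ with vertex set $Z$ such that
\begin{itemize}
\item[(1)] every vertex has degree at most $A$;
\item[(2)] $H$ has at most $|Z|+\frac32g$ edges;
\item[(3)] $d_H(z,z')\leq A$ whenever $d_\Sigma(z,z')\leq3$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $b$ be twice the largest cardinality of a $1$-separated subset of a ball of radius $17$ in $\Hy^2$. Put
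$$
D=72b,\qquad\epsilon_0=\frac1{4b},\qquad A=bD .
$$
Let $Z_0=\{z\in Z:B(z,4)\subset U\}$. Call two points of $Z$ \textit{neighbors} if their distance is at most $3$. Each point has at most $b$ neighbors.

\textit{Step 1: a graph on the quotient.}
Let $\pi:U\to Q=U/\iota$ be the double covering. Give $Q$ the Riemannian metric whose pullback is $h+\iota^*h$. This pullback lies between $h$ and $5h$. A path in $Q$ from $\pi(z)$ to $\pi(z')$ has a lift ending at $z'$, which starts at $z$ or at $\iota z$. Therefore
\begin{equation}\label{eq.deg}
\#\{z'\in Z_0:\ d_Q(\pi z,\pi z')<17\}\leq b\qquad\text{for each }z\in Z_0 .
\end{equation}

For each pair of neighbors in $Z_0$, a shortest geodesic between them lies in $U$. It projects to a path in $Q$ of length at most $3\sqrt5<7$. After a small perturbation we obtain distinct points $\bar z\in Q$, each within $\frac1{10}$ of $\pi(z)$, and arcs of length less than $8$ in general position which join $\bar z$ to $\bar z'$ for all such pairs. Let $\Theta$ be the union of these points and arcs. With the crossings added as vertices, $\Theta$ is a finite graph embedded in $Q$.

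Every vertex of $\Theta$ is within distance $4$, along $\Theta$, of some $\bar z$. A shortest-path forest rooted at these points consists of disjoint trees $T_z\ni\bar z$ that contain all the vertices of $\Theta$. Every vertex of $T_z$ is within distance $4$ of $\bar z$.

Define a simple graph $\Xi$ on $Z_0$ by joining $z\neq z'$ whenever some edge of $\Theta$ joins $T_z$ to $T_{z'}$. Fix one such edge of $\Theta$ for each edge of $\Xi$. If $z$ and $z'$ are adjacent, then $d_Q(\bar z,\bar z')\leq16$. By \eqref{eq.deg}, the degrees of $\Xi$ are at most $b$.

Now let $z,z'\in Z_0$ be neighbors. The arc joining $\bar z$ to $\bar z'$ meets only trees whose roots are within distance $12$ of $\bar z$. By \eqref{eq.deg} there are at most $b$ such trees, so
\begin{equation}\label{eq.dist}
d_\Xi(z,z')\leq b .
\end{equation}

\textit{Step 2: removing the short cycles.}
Among the subgraphs of $\Xi$ with vertex set $Z_0$ and no cycle of length at most $D$, let $\Xi'$ be a maximal one. By maximality, the ends of any edge of $\Xi$ are at distance at most $D$ in $\Xi'$. Let $V=|Z_0|$, and let $E$ be the number of edges of $\Xi'$. Then $E\leq\frac12b|Z|\leq9bg$.

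Take the trees $T_z$ together with the edges of $\Theta$ chosen for $\Xi'$, and lift them to $U$. Each tree lifts to two disjoint trees. Contracting all the lifted trees does not change the homeomorphism type of $\Sigma$. We obtain a graph embedded in $\Sigma$ which is a double cover of $\Xi'$. It has $2V$ vertices, $2E$ edges and no cycle of length at most $D$.

A component of its complement has Euler characteristic at most $0$ unless it is a disc. Since $\Sigma$ is not a sphere, the boundary walk of such a disc contains a cycle, and so has length greater than $D$. The boundary walks have total length $4E$, so there are at most $4E/D$ discs. Euler's formula gives
$$
2-2g\leq2V-2E+\frac{4E}{D},
$$
and therefore
\begin{equation}\label{eq.half}
E\leq V+g+\frac{2E}{D}\leq V+\frac54g .
\end{equation}

\textit{Step 3: the remaining points.}
Let $H$ be the graph on $Z$ consisting of $\Xi'$ and of an edge from each point of $Z\setminus Z_0$ to each of its neighbors. There are at most $b\epsilon_0g=g/4$ new edges, so (2) follows from \eqref{eq.half}. The degrees are at most $2b$, which gives (1). Property (3) follows from \eqref{eq.dist} and the choice of $\Xi'$. Since $Z$ is $1$-dense, any two of its points are joined by a chain of neighbors. So $H$ is connected.
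\end{proof}

Let $\mathcal H_g$ be the set of isomorphism classes of connected simple graphs with $V\leq17g$ vertices, at most $V+\frac32g$ edges, and degrees at most $A$.

By a \textit{list structure} we mean a finite set $P$ together with an ordered list of points of $P$ attached to each point of $P$. We call it \textit{$(B,g)$-compressible} if the lists have length at most $B$, and there are $H\in\mathcal H_g$ and a map $j$ from $P$ to the vertices of $H$ such that
\begin{itemize}
\item[(i)] each fiber of $j$ has at most $B$ points;
\item[(ii)] $d_H(jp,jp')\leq B$ whenever $p'$ is in the list of $p$.
\end{itemize}

\begin{lemma}\label{lem.count}
Up to isomorphism there are at most $C(B)^g\,g^{3g/2}$ list structures which are $(B,g)$-compressible.
\end{lemma}
\begin{proof}
A graph in $\mathcal H_g$ consists of a spanning tree and at most $k=\lfloor\frac32g\rfloor+1$ further edges. There are at most $4^V$ unlabelled trees with $V$ vertices. The number of choices for the further edges is at most
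$$
\sum_{i\leq k}\binom{(17g)^2}{i}\leq\left(\frac{e(17g)^2}{k}\right)^k\leq C^gg^{3g/2}.
$$
Hence $|\mathcal H_g|\leq C^gg^{3g/2}$, with a larger universal constant $C$.

Fix $H$. Choose the sizes of the fibers of $j$, in at most $(B+1)^{17g}$ ways, and number the points in each fiber. There are at most $17Bg$ points. By (i), (ii) and the bound on the degrees of $H$, the number of possible lists for each point is bounded in terms of $B$.
\end{proof}

\section{Proof of Theorem \ref{thm.main}}\label{sec.6}

Take $\epsilon_1$ from Lemma \ref{lem.window} and $\epsilon_0$ from Proposition \ref{prop.graph}. Define the universal constants
$$
c=10^{-5}\epsilon_0\epsilon_1,\qquad T=T(c),\qquad R=2e^{2T},
$$
where $T(c)$ is given by Proposition \ref{prop.descent}. Call a surface of genus $g$ \textit{exceptional} if it has a filling with $V_R\leq cg$. Both parts of the theorem follow from one deterministic statement.

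\begin{proposition}\label{prop.main}
There is a universal constant $B_0$ such that the following holds for all $\delta,m$ and all $g\geq g_0(\delta,m)$. If $\Sigma\in\M_g(\delta,m,R)$ is exceptional, then there are $H\in\mathcal H_g$ and a map $j$ from $\Sigma$ to the vertices of $H$, whose fibers have diameter at most $B_0$, such that
$$
d_H(jy,jy')\leq B_0\left(d_\Sigma(y,y')+1\right)\qquad\text{for all }y,y'\in\Sigma .
$$
\end{proposition}
\begin{proof}
Apply Proposition \ref{prop.descent} with $\epsilon=c$. We obtain a surface $\Sigma'$ and a filling of it, which defines $U\subset\Sigma'$ and $\iota$ as in Section \ref{sec.4}. Let $\mathcal B\subset\Sigma'$ be the set of points that are not $\epsilon_1$-round or have $v>\epsilon_1$. Since $c\leq\epsilon_1$, Proposition \ref{prop.descent} and Lemma \ref{lem.vol} give
$$
\Area(\mathcal B)\leq cg+\frac{93\cdot61\,cg}{\epsilon_1}\leq\frac{\epsilon_0g}{10}.
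$$

Let $Z\subset\Sigma'$ be a maximal $1$-separated set. The balls $B(z,\frac12)$ with $z\in Z$ are disjoint. By \eqref{eq.short} and Lemma \ref{lem.thin}, at most $C(\delta,m)$ points of $Z$ have $\inj<\frac12$. For each of the other points, $B(z,\frac12)$ has area at least $\pi/4$. Hence $|Z|\leq17g$ for large $g$.

If $B(z,4)\not\subset U$, then $B(z,\frac12)\subset\mathcal B$ by Lemma \ref{lem.window}. The number of such $z\in Z$ is at most
$$
\frac4\pi\cdot\frac{\epsilon_0g}{10}+C(\delta,m)\leq\epsilon_0g
$$
for large $g$. So Proposition \ref{prop.graph} applies and gives a graph $H\in\mathcal H_g$ on $Z$.

Let $\psi:\Sigma\to\Sigma'$ be an $e^{2T}$-quasiconformal homeomorphism, and let $j(y)$ be a point of $Z$ nearest to $\psi(y)$. The bound on the fibers follows from \eqref{eq.qi} for $\psi^{-1}$. Divide a shortest geodesic from $\psi(y)$ to $\psi(y')$ into steps of length at most $1$. The nearest points of $Z$ form a chain in which consecutive points are at distance at most $3$. The last assertion now follows from Proposition \ref{prop.graph}(3) and \eqref{eq.qi}.
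\end{proof}

\subsection{Proof of Theorem \ref{thm.main}-(a)}
Mirzakhani and Petri \cite{MPe} proved that, for the Weil--Petersson measure, the number of primitive closed geodesics of length at most $r$ converges in distribution as $g\to\infty$. The limit is a Poisson variable with mean $\int_0^r(\cosh t-1)\,t^{-1}dt$. So for each $\alpha>0$ there are $\delta$ and $m$ such that $\M_g(\delta,m,R)$ has probability at least $1-\alpha$ for all large $g$. It remains to show that, for fixed $\delta$ and $m$, the set $\mathcal E_g$ of exceptional surfaces in $\M_g(\delta,m,R)$ has probability tending to zero.

Let $\Sigma\in\mathcal E_g$ and put $s=\delta/10$. Choose a maximal $s$-separated set $P\subset\Sigma$. Subdividing its Delaunay cells by diagonals gives a simplicial geodesic triangulation with vertex set $P$. The edge lengths lie in $[s,2s]$ and the circumradii are at most $s$. Thus the triangles belong to a compact family of nondegenerate triangles, the degrees are bounded, and there are at most $C(\delta)g$ edges.

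Attach to each vertex the list of its adjacent vertices in cyclic order. This list structure determines the oriented triangulation. By Proposition \ref{prop.main} it is $(B,g)$-compressible for some $B=B(\delta)$. By Lemma \ref{lem.count}, at most $C(\delta)^gg^{3g/2}$ triangulations occur.

Let $r_0$ be the constant of Lemma \ref{lem.WP} in the appendix. There is $\theta=\theta(\delta)>0$ with the following property. If two of these surfaces have isomorphic oriented triangulations, and corresponding edge lengths differ by at most $\theta$, then the surfaces are at Teichm\"uller distance less than $r_0$. To see this, map each triangle to the corresponding one by the projective map that matches their vertices as unit vectors in the hyperboloid model. These maps agree along the edges, and they are uniformly close to isometries when $\theta$ is small.

For each triangulation there are at most $C(\delta)^g$ ways to specify the edge lengths to within $\theta$. So $\mathcal E_g$ is covered by the images of $C(\delta)^gg^{3g/2}$ Teichm\"uller balls of radius $r_0$. By Lemma \ref{lem.WP},
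$$
\Vol_{WP}(\mathcal E_g)\leq C(\delta)^g\,g^{3g/2}.
$$
On the other hand, $\Vol_{WP}(\M_g)\geq C^{-g}(2g)!$ by Schumacher and Trapani \cite{ST}. The quotient is at most $C(\delta)^gg^{-g/2}$, which tends to zero. \qed

\subsection{Proof of Theorem \ref{thm.main}-(b)}
Let $k$ be the genus of $S$. By Hurwitz's formula,
$$
\left|\mathrm{Hom}(\pi_1S,\mathfrak S_N)\right|=(N!)^{2k-1}\sum_\chi\chi(1)^{2-2k}\geq(N!)^{2k-1},
$$
where $\chi$ runs over the irreducible characters of $\mathfrak S_N$. By Liebeck and Shalev \cite{LS}, the cover $\Sigma$ is connected with probability tending to one. Its genus is then $g=N(k-1)+1$. Its systole is at least $\delta=\min\{1,\mathrm{sys}(S)\}$.

Magee and Puder \cite{MPu} proved that each fixed nontrivial element of $\pi_1S$ has an expected number of fixed points that stays bounded as $N\to\infty$. Only finitely many conjugacy classes have length at most $R$. Hence the expected number of closed geodesics of length at most $R$ in $\Sigma$ stays bounded. By Markov's inequality, it again suffices to treat the exceptional connected covers in $\M_g(\delta,m,R)$ for fixed $m$.

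Fix a base point of $S$ and loops generating $\pi_1S$. Let $P$ be the fiber of $\Sigma$ over the base point; it is $\delta$-separated. Attach to each point of $P$ the list of its images under the generators. This list structure determines the homomorphism up to conjugation in $\mathfrak S_N$. By Proposition \ref{prop.main} it is $(B,g)$-compressible for some $B=B(S)$. By Lemma \ref{lem.count}, the probability in question is at most
$$
\frac{N!\;C(S)^g\,g^{3g/2}}{(N!)^{2k-1}}\leq C'(S)^N\,N^{-(k-1)N/2},
$$
which tends to zero. \qed

\section{Appendix}\label{sec.app}

We prove the volume bound used in part (a). The boundedness of the K\"ahler potential below is the mechanism behind McMullen's bounded primitive for the Weil--Petersson form \cite{Mc}.

\begin{lemma}\label{lem.WP}
There are universal constants $r_0>0$ and $C$ such that, for every $g\geq2$, every Teichm\"uller ball of radius $r_0$ in genus $g$ has Weil--Petersson volume at most $C^g$.
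\end{lemma}
\begin{proof}
Let $\Sigma$ be the center and put $d=3g-3$. The Bers embedding based at $\Sigma$ identifies $\mathcal T$ with a domain in $\mathbb C^d$, and $\Sigma$ with $0$. For the hyperbolic supremum norm $\|\cdot\|$, this domain contains the ball of radius $\frac12$ and lies in the ball of radius $\frac32$. By Royden's theorem the Teichm\"uller metric is the Kobayashi metric; see \cite{Hu} for these facts. The Schwarz lemma therefore gives a universal $r_0>0$ such that
$$
\{d_{\mathcal T}(\Sigma,\cdot)<r_0\}\subset\{\|q\|<\tfrac18\},\qquad
\{\|q\|<\tfrac14\}\subset\{d_{\mathcal T}(\Sigma,\cdot)<1\}.
$$

Consider the renormalized volume of the quasi-Fuchsian manifold with conformal infinity $\Sigma'\sqcup\overline\Sigma$, as a function of $\Sigma'$. A universal multiple $u$ of this function is a K\"ahler potential for the Weil--Petersson metric \cite{TT,KS}, so that $\omega_{WP}=dd^cu$. We have $u(0)=0$. Nehari's inequality gives $\|\varphi\|_1\leq6\pi g$ on $\Sigma'$. By Lemma \ref{lem.var},
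$$
|u|\leq M:=C_1g\qquad\text{on }\{\|q\|<\tfrac14\},
$$
with $C_1$ universal. Put $a=3M/\log2$ and
$$
u_1(q)=a\log^+(8\|q\|)-M .
$$
Then $u_1\leq u$ on $\{\|q\|<\frac18\}$, while $u_1>u$ near $\{\|q\|=\frac14\}$. Let $u_2$ equal $\max(u,u_1)$ on $\{\|q\|<\frac14\}$ and $u_1$ elsewhere. This function is continuous and plurisubharmonic on $\mathbb C^d$, and it equals $a\log|q|+O(1)$ at infinity. With $dd^c=2i\partial\bar\partial$, every such function has total Monge--Amp\`ere mass $(2\pi a)^d$; see \cite[Chapter 5]{Kl}. Since $u_2=u$ on $\{\|q\|<\frac18\}$, we conclude that
$$
\Vol_{WP}\{\|q\|<\tfrac18\}=\frac1{d!}\int_{\|q\|<1/8}(dd^cu)^d\leq\frac{(2\pi a)^d}{d!}\leq\left(\frac{2\pi ea}{d}\right)^d .
$$
The ratio $a/d$ is bounded independently of $g$, which proves the lemma.
\end{proof}

\end{document}
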